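\documentclass[10pt]{article}
\usepackage{amssymb,mathtools,amsthm}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\Z{\mathbf Z}
\def\R{\mathbf R}
\def\B{\mathcal B}
\def\N{\mathcal N}
\def\C{\mathcal C}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\Dil}{Dil}

\newcommand*{\head}[1]{\subsubsection*{\mathversion{bold}#1}}
\newcommand*{\subhead}[1]
 {\addvspace\medskipamount\noindent{\mathversion{bold}\bf\itshape #1\/}}
\newenvironment*{claim}[1][]
 {\begin{trivlist}\item[\hskip\labelsep{\bf #1}]\it}{\end{trivlist}}
\newenvironment*{demo}[1][]
 {\begin{trivlist}\item[\hskip\labelsep{\it #1}]}{\end{trivlist}}

\begin{document}

\title{\large\bf On homotopy classes of small dilation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
For all $k\ge(m+8)/3$, we determine the homotopy classes of maps
$S^m\to S^n$ that contain maps of arbitrarily small $k$-dilation.
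For classes of high Adams filtration, we construct such maps with
$k/m$ close to zero.
\end{abstract}


\head{\S~1. Introduction}

Spaces are pointed. $S^n$ is the unit sphere. PL means ``piecewise
linear''.

\subhead{Small classes.}
The {\it $k$-dilation\/} $\Dil_kf$ of a piecewise smooth map $f$ is
the supremum of the norm of $\Lambda^kdf$. Let $Y$ be a closed
Riemannian manifold. We call a class $u\in\pi_m(Y)$ {\it $k$-small\/}
if it contains smooth maps of arbitrarily small $k$-dilation. Such
classes form a subgroup \cite{Gu1}.

Gromov \cite{Gro} asked how the $k$-dilation of a map $S^m\to S^n$ is
related to its homotopy class. To describe the $k$-small classes in
$\pi_m(S^n)$ is the ``Main Question'' of Guth's paper \cite{Gu2}.
Suppose that $m>n$. All classes are $k$-small if $k>n$ (trivially) or
$k>(m+1)/2$ (the h-principle of \cite{Gu2}). For
$k\le\min(n,(m+1)/2)$, there are two obstructions. A class $u$ is not
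$k$-small if $m=2n-1$ and its Hopf invariant is non-zero (Gromov, see
\cite[\S~1]{Gu2}), or if the cone $S^n\cup_ue^{m+1}$ carries a
non-trivial Steenrod square \cite{Gu2}. Let us call $u$ {\it
quadratically trivial\/} if neither happens.

The general construction available in this range is by suspension: a
class suspended from $\pi_{m_0}(S^{n_0})$ is $k$-small for
$k>n_0m/m_0$ \cite[Proposition~1]{Gu1}. For the non-zero class in
$\pi_m(S^{m-2})$, for example, this gives only $k>m/2$.

\subhead{Main results.}

\begin{claim}[1.1. Theorem.]
Let $m>n$ and $(m+8)/3\le k\le\min(n,(m+1)/2)$. Then a class in
$\pi_m(S^n)$ is $k$-small if and only if it is quadratically trivial.
\end{claim}

The new part is ``if''. With the results quoted above, the theorem
answers the question for all $k\ge(m+8)/3$, both stably and unstably.
Note that for $m\ge2n$ every class is quadratically trivial.

For smaller $k$, we obtain sufficient conditions only. Let
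$\tilde\Z[X]$ be the free abelian group on a space $X$ modulo the
basepoint. Put $T^0(X)=X$, and let $T^{s+1}(X)$ be the homotopy fibre
of the inclusion $T^s(X)\to\tilde\Z[T^s(X)]$. A class in $\pi_m(Y)$
has {\it depth\/} at least $s$ if it comes from $\pi_m(T^s(Y))$. For
the stable stems, the depth is bounded below by the Adams filtration
(Lemma~11.1).

\begin{claim}[1.2. Theorem.]
Let $k\ge r\ge3$ and $r(k-2)\ge m+2$. Let $Y$ be a $(k-2)$-connected
closed Riemannian manifold and $u\in\pi_m(Y)$ be a class of depth at
least $r-2+\lfloor\log_2(r-1)\rfloor$. Then $u$ is $k$-small.
\end{claim}

\begin{claim}[1.3. Theorem.]
Let $p$ be a prime, $n<m\le2n-2$, and $p(k-2)\ge m$. Then every
$p$-primary class in $\pi_m(S^n)$ is $k$-small.
\end{claim}

The problem of extending Guth's results to odd primes is mentioned in
\cite{Che}.

\begin{claim}[1.4. Corollary.]
For each $r\ge3$, there is a set $\Theta$ of positive integers, with
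$(\log N)^{O(1)}$ elements below $N$, such that the following holds.
If $n<m\le2n-2$, $m-n\notin\Theta$, $k\ge r$, and $r(k-2)\ge m+2$, then
every class in $\pi_m(S^n)$ is $k$-small.
\end{claim}

\subhead{Sources of the method.}
We take the viewpoint of polynomial degree from Podkorytov's paper \cite{Pod} on invariants
of finite degree. There, a space is embedded in a simplicial module so
that homotopy constructions are given by polynomials whose degree does
not grow when the source is subdivided. In \cite{Pod}, this produces
invariants. We use polynomial functors to produce maps. If a class is invisible to
suitable polynomial equations of the space (the simplest one is
written out in \S~8), then it is carried by a polynomial functor on
finite sets with connective derivatives. The cells of this functor are
realized by the same formulas on all simplices of all subdivisions.
Their number grows more slowly than their volume decreases, and this
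leaves room to shrink the map. Theorems 1.1 and 1.2 follow from the
resulting claim~7.1.

Our polynomial functors are Goodwillie's \cite{Goo}. The use of a fine
skeleton, over which no estimates are needed, is Guth's \cite{Gu2}.
Self-similar shrinking goes back to Kaufman \cite{Kau} and
Wenger--Young \cite{WY}. Lemma~4.1 is modelled on the sewing lemma of
rough path theory \cite{Gub,FP}.


\head{\S~2. Preliminaries}

We pass freely between spaces and simplicial sets. A map is {\it
$d$-connected\/} if its homotopy fibres are $(d-1)$-connected. A
spectrum is {\it $d$-connective\/} if its homotopy groups vanish in
degrees less than $d$. Let $I$ be the fibre of the unit map from the
sphere spectrum to $H\Z$; it is $1$-connective. The {\it fat
realization\/} of a simplicial object is the one that ignores the
degeneracies.

\subhead{Diagrams.}
Let $\C$ be a small category. A {\it cell diagram\/} is a functor $X$
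from $\C$ to simplicial sets obtained by attaching, in order of
dimension, cells of the form $\C(c,-)\times\sigma$, where $\sigma$ is
a product of simplices. Its $d$-skeleton is denoted $X^{(d)}$. Every
diagram of Kan complexes receives an objectwise weak equivalence from
a cell diagram. Maps and homotopies of diagrams are always natural.

Obstruction theory applies to cell diagrams just as to CW-complexes
(cf.\ \cite{DK}). In particular, if $Z\to Z'$ is objectwise
$d$-connected, then a map $X^{(d)}\to Z'$ lifts to $Z$ up to homotopy,
extending any lift given on a cell subdiagram. The lift is unique up
to homotopy on $X^{(d-1)}$.

The standard simplices $\Delta^e$ with their coface maps (without
codegeneracies) form a cell diagram $\Delta^\bullet$, which has one
cell in each dimension.

\subhead{Polynomial functors.}
Let $T$ be a reduced homotopy functor from spaces to spaces. By
\cite{Goo}, it has polynomial approximations $T\to P_jT$, with
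$P_0T\simeq*$, and there are natural fibre sequences
\begin{equation}\label{tower}
P_jT(X)\to P_{j-1}T(X)\to
\Omega^\infty\Sigma(\partial_jT\wedge X^{\wedge j})_{h\Sigma_j}
\end{equation}
for finite complexes $X$ (for all $X$ if $T=\Id$). The spectra
$\partial_jT$ are the {\it derivatives\/} of $T$. Their formation
preserves fibre sequences. We take all functors simplicial, so that
there are {\it assembly\/} maps
$T(X)\times\Delta^e\to T(X\wedge\Delta^e_+)$.

For $T=\Id$, we write $P_j$ and $\partial_j$. We have
$P_1=\Omega^\infty\Sigma^\infty$. The spectrum $\partial_j$ is a wedge
of $(j-1)!$ spheres $S^{1-j}$. If $X$ is $c$-connected, $c\ge1$, then
\begin{equation}\label{conv}
\text{the map $X\to P_j(X)$ is $((j+1)c+1)$-connected}
\end{equation}
(see \cite{Goo,Joh}).

\begin{claim}[2.1. Lemma.]
Suppose that $\partial_aT$ is $0$-connective for $a\le j$. Let $K$ be
a finite pointed simplicial set. Then the assembly from the fat
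realization of the simplicial space $P_jT(K_\bullet)$ to $P_jT(K)$ is
a weak equivalence.
\end{claim}

\begin{demo}[Proof.]
The spectra $\Sigma(\partial_aT\wedge X^{\wedge a})_{h\Sigma_a}$ are
$1$-connective, and their formation commutes with realization. Hence
their infinite loop spaces are connected and commute with realization
too. Realization preserves fibre sequences with connected bases. It
remains to use \eqref{tower} and induction.
\qed
\end{demo}

\begin{claim}[2.2. Lemma.]
Fix smooth triangulations of $S^m$ and $Y$. If a class $u\in\pi_m(Y)$
contains PL maps of arbitrarily small $k$-dilation, then it is
$k$-small.
\end{claim}

\begin{demo}[Proof.]
Precomposing with a fixed map, we regard a representative as a map
$f\colon\R^m\to Y$ that is constant outside the unit cube and smooth
on each simplex of a rectilinear triangulation.

Suppose that $f$ is smooth near the $(d-1)$-skeleton. Near each
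$d$-simplex, use coordinates $(x,y)$, with $x$ along the simplex and
$y$ orthogonal to it. Precompose $f$ with the map
$$
(x,y)\mapsto(x,(1-\chi(x)\psi(y/\epsilon))y).
$$
Here $\psi$ is a fixed bump function equal to $1$ near $0$, and $\chi$
is a cut-off function supported inside the simplex and equal to $1$
near its points at which $f$ is not smooth. For small $\epsilon$, this
map sends each simplex to itself, and its Lipschitz constant is
bounded in terms of $\psi$ alone. The composite is smooth near the
$d$-skeleton. After $m$ steps we get a smooth map, and the dilation
has grown by a bounded factor.
\qed
\end{demo}


\head{\S~3. Models}

From now on, $k\ge3$ and $c=k-2$. Polyhedra may be infinite.

A {\it model\/} $Z$ assigns to each $\Delta^e$ a pointed simply
connected polyhedron $Z(\Delta^e)$ with a PL map $b$ to a Euclidean
space. To each {\it affine\/} map $g\colon\Delta^e\to\Delta^{e'}$ it
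assigns, functorially, a pointed PL map $g_*$. For a PL map $f$ from a
compact Euclidean polyhedron to $Z(\Delta^e)$, put
$\Dil f=\Dil_k(b\circ f)$. We require that
\begin{equation}\label{weight}
\Dil(g_*f)\le C(e,e')\,\lambda^\kappa\Dil f,
\end{equation}
where $\lambda$ is the Lipschitz constant of $g$. The number $\kappa$,
$0<\kappa\le k$, is the {\it weight\/} of the model.

\subhead{The main example.}
Let $\langle\Delta^e\rangle$ be the simplicial complex whose simplices
are all finite non-empty sets of points of $\Delta^e$. It contains
$\Delta^e$ as the simplex spanned by the vertices. Let $Q(\Delta^e)$
be the union of $\langle\Delta^e\rangle$ and the cone over its
$c$-skeleton, the apex being the basepoint. This complex is
$c$-connected. Let $b$ be linear on simplices and send a vertex $x$ to
$x$ and the apex to $0$.

The simplices of the cone have dimension less than $k$ and thus
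contribute nothing to dilation. On $\langle\Delta^e\rangle$, we have
$b\circ g_*=g\circ b$. Hence $Q$ is a model of weight $k$. So is the
wedge $Q_J=J\wedge Q$, where $J$ is a finite pointed set. So is
$W\vee Q_J$, where $W$ is a simply connected polyhedron on which we
put $b=0$ and $g_*=\mathrm{id}$.

\subhead{Sequences.}
A sequence $(f_i)$ of PL maps from a compact polyhedron to
$Z(\Delta^e)$ is {\it bounded\/} if $\sup\Dil f_i<\infty$, and {\it
null\/} if $\Dil f_i\to0$. Both properties survive precomposition with
a fixed PL map. The bounded and the null sequences of PL singular
simplices therefore form Kan complexes
$$
\B Z(\Delta^e)\supseteq\N Z(\Delta^e).
$$
They have the same $(k-1)$-skeleton and are simply connected. Put
$$
M_D(\Delta^e)=\pi_D(\B Z(\Delta^e),\N Z(\Delta^e)).
$$
These groups are abelian and vanish for $D<k$. The alternating sum
$\delta$ of the cofaces makes $M_D(\Delta^\bullet)$ a cochain complex.


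\head{\S~4. Subdivision}

\begin{claim}[4.1. Lemma.]
Let $Z$ be a model of weight $\kappa$. If $ek<\kappa D$, then
$H^e(M_D(\Delta^\bullet))=0$.
\end{claim}

\begin{demo}[Proof.]
By \eqref{weight}, all maps to $Z(\Delta^0)$ have zero dilation. We
may thus assume $e\ge1$ and $D\ge k$.

Put $\square=[0,1]^D$, pointed at a vertex. An element of
$M_D(\Delta^e)$ has a {\it representative\/}: a bounded sequence of
pointed maps on $\square$ that is null on $\partial\square$. Two
representatives give the same element exactly when they are joined by
a {\it homotopy\/}: a bounded sequence of pointed homotopies that is
null on $\partial\square\times[0,1]$. In both cases, put
$\|f\|=\limsup_i\Dil f_i$.

(1) {\it Sums.\/}
A signed sum of representatives $f^1,\dotsc,f^L$ is formed as
$(f^1\vee\dotsb\vee f^L)\circ\phi$, where
$$
\phi\colon(\square,\partial\square)\to
(\textstyle\bigvee_L\square,\bigvee_L\partial\square)
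$$
is a pointed PL map that has the given signs as its degrees and does
not depend on $i$. The group $\pi_D$ of the target pair is $\Z^L$.
Consequently, two iterated sums in which each $f^l$ occurs with the
same total coefficient are joined by a {\it rearrangement\/} homotopy
of norm at most $C\max_l\|f^l\|$, where $C$ depends only on the maps
$\phi$ used.

We can choose $\phi$ so that it maps $L$ disjoint cubes of side at
least $L^{-1/D}/4$ by similarities onto the $L$ copies of $\square$
and maps the rest to $\bigvee\partial\square$. Indeed, the rest
retracts to the boundaries of the small cubes joined by a tree. On the
rest, the sum is a null sequence. So such an {\it economical\/} sum
has norm at most
\begin{equation}\label{econ}
4^kL^{k/D}\max_l\|f^l\|.
\end{equation}
The same bound holds for economical sums of homotopies.

(2) {\it The subdivision operator.\/}
An integral combination of affine maps $\Delta^e\to\Delta^{e'}$, that
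is, an affine singular chain, induces a homomorphism
$M_D(\Delta^e)\to M_D(\Delta^{e'})$. The $N$-fold edgewise subdivision
\cite{EG} cuts $\Delta^e$ into $N^e$ simplices of diameter $O(1/N)$.
It is compatible with faces. Order its vertices lexicographically, and
let $S$ be the operator induced by its fundamental chain. The equality
$S\delta=\delta S$ holds already for the chains. By acyclic models,
subdivision of affine chains is naturally chain homotopic to the
identity. Hence, for a cocycle $x\in M_D(\Delta^e)$, there is
$z\in M_D(\Delta^{e-1})$ such that
$$
x=\delta z+Sx.
$$

By \eqref{weight} and \eqref{econ}, in an economical sum of at most
$N^e+e+1$ terms, those coming from $Sf$ contribute at most
$CN^{ek/D-\kappa}\|f\|$ to the norm. This applies to $f$ over
$\Delta^e$ and over $\Delta^{e-1}$, with $C$ independent of $N$. Fix
$N$ so large that $CN^{ek/D-\kappa}\le1/4$.

(3) {\it Iteration.\/}
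Choose representatives, denoted again $x$ and $z$, and a homotopy $H$
from $x$ to the economical sum $\delta z+Sx$. Using fixed economical
sums, define representatives
$$
y^0=*,\quad y^{\nu+1}=z+Sy^\nu,\qquad x^0=x,\quad x^{\nu+1}=Sx^\nu.
$$
The norms $\|y^\nu\|$ are bounded, and $\|x^\nu\|\le4^{-\nu}\|x\|$.

We construct homotopies $H^\nu$ from $x$ to $\delta y^\nu+x^\nu$, this
sum being formed in the same way for all $\nu$. Let $H^0$ be a
rearrangement. Let $H^{\nu+1}$ be the concatenation of three
homotopies: $H$, the economical sum $\delta z+SH^\nu$, and the
rearrangement
$$
\delta z+S(\delta y^\nu+x^\nu)\sim\delta(z+Sy^\nu)+Sx^\nu.
$$
The pattern of this rearrangement does not depend on $\nu$. Tripling
the speed of a homotopy multiplies its dilation by at most $3$. Thus
$$
\|H^{\nu+1}\|\le\max(C',\tfrac34\|H^\nu\|)
$$
with $C'$ independent of $\nu$, and the norms $\|H^\nu\|$ are bounded.

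Now let $\nu(i)$ tend to infinity sufficiently slowly. Then
$y=(y_i^{\nu(i)})$ is a representative, $x'=(x_i^{\nu(i)})$ is a null
sequence, and $(H_i^{\nu(i)})$ is a homotopy from $x$ to
$\delta y+x'$. So $x=\delta y$ in $M_D(\Delta^e)$.
\qed
\end{demo}


\head{\S~5. Shrinkable families}

Let $Z$ be a $\C$-diagram of models of weight $\kappa$. This means
that its structure maps are pointed, are PL, commute with the maps
$g_*$, and do not increase dilation. Then $\B Z(\Delta^\bullet)$ and
$\N Z(\Delta^\bullet)$ are diagrams with two indices. So is the cell
diagram $A\times\Delta^\bullet$, for a cell diagram $A$ on $\C$.

\begin{claim}[5.1. Lemma.]
Let $A_0\subseteq A$ be a cell subdiagram such that all cells outside
it have dimension at least $a\ge1$. Let $d(k-\kappa)<ak$. Let
$$
f\colon(A\times\Delta^\bullet)^{(d+1)}\to\B Z(\Delta^\bullet)
$$
be a map taking the cells of $A_0\times\Delta^\bullet$ to
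$\N Z(\Delta^\bullet)$. Then the restriction of $f$ to the
$d$-skeleton is homotopic to a map to $\N Z(\Delta^\bullet)$. The
homotopy is stationary on $A_0\times\Delta^\bullet$ and on the
$c$-skeleton.
\end{claim}

\begin{demo}[Proof.]
The obstructions lie in the groups
$H^D(A\times\Delta^\bullet,A_0\times\Delta^\bullet;M_D)$,
$k\le D\le d$. Filter the cochain complex by the dimension of the cell
of $A$. The $a'$th quotient, $a'\ge a$, is a product of complexes
$M_D(\Delta^\bullet)$ shifted by $a'$. We have $(D-a')k<\kappa D$, so
this quotient has no cohomology in degree $D$, by Lemma~4.1. Thus the
obstruction groups vanish. Removing the $D$th obstruction does not
alter the $(D-2)$-skeleton.
\qed
\end{demo}

A {\it family\/} is a map from a diagram to the complex of PL singular
simplices of $Z(\Delta^\bullet)$. By means of constant sequences, it
is also a map to $\B Z(\Delta^\bullet)$. We call it {\it shrinkable\/}
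if it is homotopic there to a map to $\N Z(\Delta^\bullet)$. A family
homotopic to a shrinkable one is shrinkable.


\head{\S~6. Families of Whitehead products}

Lemma~5.1 says nothing about the $0$-cells of $A$. Those that we shall
meet are sums of Whitehead products in which one factor is composed
with a class of positive stem. We shrink the other factors first,
ignoring that one, and then shrink it at a much finer scale.

\begin{claim}[6.1. Lemma.]
Let $2\le j<k$ and $d=(j+1)c-1$. Let $J$ be a finite pointed set and
$\xi\in P_j(J)$ be a point whose component comes from
$\pi_0(\partial_j\wedge J^{\wedge j})$. Let
$f\colon(\Delta^\bullet)^{(d)}\to Q_J(\Delta^\bullet)$ be a family
that lifts, up to homotopy, the map
$$
\Delta^\bullet\to P_j(J\wedge\Delta^\bullet_+)\to
P_j(Q_J(\Delta^\bullet))
$$
given by the assembly at $\xi$. Then $f$ is shrinkable.
\end{claim}

\begin{demo}[Proof.]
Put $L(U,V)=\partial_j\wedge U\wedge V^{\wedge(j-1)}$. By
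\eqref{tower}, there is a natural map
$\Omega^\infty L(U,V)\to P_j(U\vee V)$. The spectrum
$\partial_j\wedge J^{\wedge(j-1)}$ is a finite wedge of spheres
$S^{1-j}$. Hence there are a finite wedge $E$ of spheres $S^{j-1}$, a
stable map $\beta\colon E\to J$, and a class $\xi'\in\pi_0L(E,J)$ that
gives the component of $\xi$ after applying $\beta$ and folding
$J\vee J\to J$.

(1) {\it The first factor.\/}
The map $\beta$ gives a map
$E\wedge\Delta^\bullet_+\to P_1(Q_J(\Delta^\bullet))$. Since the
target is $c$-connected, we may assume that it is constant on the
$c$-skeleton. By \eqref{conv}, it lifts on the $(2c+1)$-skeleton to a
family with the same property. Put
$$
W^\bullet=(E\wedge\Delta^\bullet_+)^{(2c)}/
(E\wedge\Delta^\bullet_+)^{(c)}.
$$
We obtain a family $\gamma\colon W^\bullet\to Q_J(\Delta^\bullet)$. By
Lemma~5.1 with $A=E$ and $A_0=*$, it is shrinkable through pointed
maps.

The simplicial sets $W^e$ are $c$-connected. Since $j-1\le c$, $W^0$
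is a point. We regard $W^e$ as a polyhedron by means of the fat
realization.

(2) {\it The other factors.\/}
Assembly in the two variables turns $\xi'$ into a map of diagrams
$$
\Delta^e\times\Delta^{e'}\to
\Omega^\infty L(E\wedge\Delta^e_+,Q_J(\Delta^{e'})).
$$
If we replace the first argument by its $2c$-skeleton, the cofibre of
the resulting map of spectra $L$ has connectivity
$$
(1-j)+(2c+1)+(j-1)(c+1)=d+2,
$$
that is, it is $(d+2)$-connective. So, on the $(d+1)$-skeleton, our
map lifts through this replacement. Pass to $W^e$ and then to
$P_j(W^e\vee Q_J(\Delta^{e'}))$. By \eqref{conv}, the result lifts to
a family
$$
w\colon(\Delta^e\times\Delta^{e'})^{(d+1)}\to
W^e\vee Q_J(\Delta^{e'}).
$$
Since $L(W^0,-)$ is contractible, we can take $w$ constant for $e=0$.

Apply Lemma~5.1 to the diagram of models $W^\bullet\vee Q_J$, with
$A=\Delta^\bullet$ and $A_0=A^{(0)}$. It shows that $w$ is shrinkable
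on the $d$-skeleton. Recall that dilation in these models ignores the
part mapped to $W^e$.

(3) {\it Substitution.\/}
By induction on $e\le d$, choose PL maps
$\Delta^e\to(\Delta^e\times\Delta^e)^{(e)}$ compatible with cofaces;
they are naturally homotopic to the diagonals. Compose them with $w$
and then with $(\gamma,\mathrm{id})$. This gives a family
$f'\colon(\Delta^\bullet)^{(d)}\to Q_J(\Delta^\bullet)$. By
construction and the naturality of
$\Omega^\infty L(U,V)\to P_j(U\vee V)$, it lifts the assembly at
$\xi$. By \eqref{conv}, it is homotopic to $f$.

Let $(\gamma_i)$ and $(w_i)$ be the null sequences obtained in (1) and
(2), together with their bounded homotopies from $\gamma$ and $w$. For
each $i$, the homotopy from $w$ to $w_i$ is determined by finitely
many PL maps of compact polyhedra. Replace $(\gamma_i)$ by a
subsequence so that, on the part that the $i$th of these homotopies
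maps to $W^e$, its composite with $\gamma_i$ has dilation at most
$1/i$.

Now deform $f'$ in two steps. First move $\gamma$ to $\gamma_i$,
keeping $w$ fixed. Then move $w$ to $w_i$, keeping $\gamma_i$ fixed.
Both homotopies are bounded, and the final sequence is null.
\qed
\end{demo}


\head{\S~7. Functors with connective derivatives}

\begin{claim}[7.1.]
Let $2\le j<k$ and $(j+1)(k-2)\ge m+2$. Let $T\to\Id$ be a natural
transformation of reduced homotopy functors such that $\partial_aT$ is
$1$-connective for $a<j$ and $\partial_jT$ is $0$-connective. Let $Y$
be a $(k-2)$-connected closed Riemannian manifold. Then every class
$u$ in the image of $\pi_m(T(Y))\to\pi_m(Y)$ is $k$-small.
\end{claim}

\begin{demo}[Proof.]
Put $d=(j+1)c-1$, so that $m\le d-1$.

(1) {\it A universal family.\/}
Choose a cell diagram $A$ on the category of finite pointed sets and
an objectwise weak equivalence $A\to P_jT$. Consider the map of
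diagrams
\begin{equation}\label{univ}
A(J)\times\Delta^e\to P_jT(J\wedge\Delta^e_+)\to P_j(Q_J(\Delta^e)).
\end{equation}
By \eqref{conv}, it lifts up to homotopy to a family
$f\colon(A(J)\times\Delta^e)^{(d)}\to Q_J(\Delta^e)$.

The space $P_{j-1}T(J)$ is connected by \eqref{tower}. Since
$\partial_jT$ is $0$-connective, it follows that the maps
$$
\pi_0(\partial_jT\wedge J^{\wedge j})\to
\pi_0((\partial_jT\wedge J^{\wedge j})_{h\Sigma_j})\to
\pi_0(P_jT(J))
$$
are surjective. So Lemma~6.1 applies to the restriction of $f$ to each
$0$-cell of $A$ times $\Delta^\bullet$. The resulting homotopies
together give a homotopy on the cells of
$A^{(0)}\times\Delta^\bullet$. Extend it to the whole $d$-skeleton and
apply Lemma~5.1 with $A_0=A^{(0)}$ and $\kappa=k$. We conclude that
$f$ is shrinkable on the $m$-skeleton.

(2) {\it Evaluation on $Y$.\/}
Triangulate $Y$ smoothly, the basepoint being a vertex, and order the
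vertices. Let $K$ be the corresponding simplicial set. Let $\hat Y$ be
the complex whose simplices are the finite sets of points lying in one
simplex of $Y$. There is the map $\hat Y\to Y$ that is linear on
simplices and is the identity on vertices. Since $Y$ is $c$-connected,
it extends to a PL map on the cone over the $c$-skeleton of $\hat Y$,
constant on the cone over the basepoint.

Each element of $K_e$ is an affine map from $\Delta^e$ to a simplex of
$Y$. We therefore get PL maps
\begin{equation}\label{eval}
Q_{K_e}(\Delta^e)\to Y.
\end{equation}
They are compatible with faces and extend the characteristic maps
$K_e\wedge\Delta^e_+\to Y$. They increase dilation by a bounded
factor, because the cone has dimension less than $k$.

Let $X$ be the fat realization of $A(K_\bullet)$. By Lemma~2.1, the
assembly $X\to P_jT(Y)$ is a weak equivalence. The family $f$ and the
maps \eqref{eval} define a map $F\colon X^{(m)}\to Y$. Since $f$ lifts
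\eqref{univ}, the composite of $F$ with $Y\to P_j(Y)$ is homotopic to
$X^{(m)}\to P_jT(Y)\to P_j(Y)$.

The image of $u$ in $\pi_m(P_j(Y))$ comes from $P_jT(Y)$, and thus
from a simplicial map $h$ of a triangulated $m$-sphere to $X^{(m)}$.
By \eqref{conv}, the map $Y\to P_j(Y)$ is injective on $\pi_m$. So
$F\circ h$ represents $u$.

Shrinking $f$ gives maps $F_i$ homotopic to $F$. The maps $F_i\circ h$
are PL, and their $k$-dilations tend to zero. It remains to use
Lemma~2.2.
\qed
\end{demo}


\head{\S~8. Deducing Theorem~1.1 from claim~7.1}

For a pointed set $J$, put $J^{[2]}=(J\wedge J)/\Sigma_2$. Consider
the quadratic function
$$
q\colon\tilde\Z[J]\to\tilde\Z[J^{[2]}],\qquad
\sum_xn_xx\mapsto
\sum_{\{x,y\},\,x\ne y}n_xn_y\,xy+\sum_x\binom{n_x}2x^2.
$$
It is natural in $J$ and vanishes on $J$. Apply it degreewise to a
pointed simplicial set $X$, and let $G(X)$ be its homotopy fibre. We
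have a natural map $X\to G(X)$. Let $T(X)$ be the homotopy fibre of
this map.

\begin{claim}[8.1. Lemma.]
The spectrum $\partial_1T$ is $1$-connective, and $\partial_2T$ is
$0$-connective.
\end{claim}

\begin{demo}[Proof.]
The space $X^{[2]}$ is the homotopy pushout of
$$
(X\wedge X)_{h\Sigma_2}\leftarrow X\wedge\R P^\infty_+\to X.
$$
Hence $\partial_2G=\Sigma^{-1}H\Z$, and $\partial_1G$ is the fibre of
a map $H\Z\to H\Z\wedge\Sigma\R P^\infty$.

On the symmetric square $\mathrm{SP}^2X\subseteq\tilde\Z[X]$, the
function $q$ is the collapse
$\mathrm{SP}^2X\to\mathrm{SP}^2X/X=X^{[2]}$. Take
$v\in\pi_{i+1}(\mathrm{SP}^2X,X)$. It follows that the image of its
boundary in $\pi_i(G(X))$ equals, up to sign, the image of its
Hurewicz class under the connecting homomorphism
$H_{i+1}(X^{[2]})\to\pi_i(G(X))$.

Let $X=S^N$ with $N$ large. Then $X^{[2]}=\Sigma^{N+1}\R P^{N-1}$ is
$(N+1)$-connected. By the relative Hurewicz theorem, the map
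$X\to G(X)$ is surjective on $\pi_{N+1}$. It is bijective on the lower
groups. This proves the first assertion.

Let $X=S^N\vee S^N$, and let $v$ be the top cell of
$S^N\times S^N\subseteq\mathrm{SP}^2X$. Its Hurewicz class generates
the summand $H_{2N}(S^N\wedge S^N)$, which is the contribution of the
second cross-effect. So the map
$S^{-1}=\partial_2\to\partial_2G=\Sigma^{-1}H\Z$ is bijective on
$\pi_{-1}$. This proves the second assertion.
\qed
\end{demo}

\subhead{Proof of Theorem~1.1.}
The ``only if'' part consists of the results of Gromov and Guth quoted
in \S~1. Let $u$ be quadratically trivial. By Lemma~8.1 and claim~7.1
with $j=2$, it suffices to show that $u$ vanishes in $\pi_m(G(S^n))$.

Put $C=S^n\cup_ue^{m+1}$. The inclusion
$S^n\to\tilde\Z[S^n]=K(\Z,n)$ extends to $C$. The composite of this
extension with $q$ is constant on $S^n$ and so defines an element of
$$
\pi=\pi_{m+1}(\tilde\Z[(S^n)^{[2]}])=\tilde H_{m-n}(\R P^{n-1}).
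$$
We must show that this element is zero. A simplicial abelian group is
a product of Eilenberg--MacLane spaces. So our element is the value of
a cohomology operation $H^n(C;\Z)\to H^{m+1}(C;\pi)=\pi$ on the
generator.

If $\pi=\Z/2$, then, by Serre's computation of $H^*(K(\Z,n);\Z/2)$,
the operation is a polynomial in iterated Steenrod squares, and it
vanishes in $C$. The only other non-zero case is $\pi=\Z$, $m=2n-1$.
Then the operation is rationally a multiple of the cup square, and it
vanishes because the Hopf invariant of $u$ does.
\qed


\head{\S~9. Deducing Theorem~1.2 from claim~7.1}

Put $\phi_j(s)=\max(0,s-\lfloor\log_2j\rfloor)$.

\begin{claim}[9.1. Lemma.]
The spectrum $\partial_jT^s$ is $(\phi_j(s)+1-j)$-connective.
\end{claim}

\begin{demo}[Proof.]
For $s=0$, see \S~2. Assume the assertion for $T=T^s$ and all $j$. Let
$E_j$ be the $j$th derivative of $\Sigma^\infty T$ and $F_j$ be the
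fibre of $\partial_jT\to E_j$.

The functor $T$ does not lower the connectivity of simply connected
spaces. By \eqref{conv} and \cite[Proposition~1.6]{Goo}, the functors
$T$ and $P_j\circ T$ have the same $j$th derivative. Apply the Leibniz
rule to the layers
$(\partial_l\wedge T(X)^{\wedge l})_{h\Sigma_l}$ of the latter. We see
that $F_j$ has a finite filtration whose quotients are wedges of the
spectra
$$
\partial_l\wedge E_{j_1}\wedge\dotsb\wedge E_{j_l},\qquad
j_1+\dotsb+j_l=j,\quad l\ge2.
$$

We show by induction on $j$ that $F_j$ is
$(\phi_j(s+1)+1-j)$-connective and $E_j$ is
$(\phi_j(s)+1-j)$-connective. By the induction hypothesis, the
displayed spectrum is $(\sum_a\phi_{j_a}(s)+1-j)$-connective. Some
$j_a$ is at most $j/2$, and for it $\phi_{j_a}(s)\ge\phi_j(s+1)$. This
gives the assertion about $F_j$. The one about $E_j$ follows from it
and the assumption on $\partial_jT$.

Finally, $\partial_jT^{s+1}$ is the fibre of the composite
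$\partial_jT\to E_j\to H\Z\wedge E_j$. So it fits in a fibre sequence
$F_j\to\partial_jT^{s+1}\to I\wedge E_j$, in which both outer terms
are $(\phi_j(s+1)+1-j)$-connective.
\qed
\end{demo}

\subhead{Proof of Theorem~1.2.}
Put $j=r-1$ and $s=r-2+\lfloor\log_2(r-1)\rfloor$. For $a\le j$, we
have $\phi_a(s)\ge j-1$. By Lemma~9.1, $\partial_aT^s$ is
$(j-a)$-connective. Apply claim~7.1 to $T^s$.
\qed


\head{\S~10. Primary classes}

Here we use a model with one direction that is not subdivided. Attach
to $\langle\Delta^e\rangle$ the cone over its $(k-3)$-skeleton, and
let $Q'(\Delta^e)$ be the join of the result with two poles. It is
$c$-connected. We point it at the apex of the cone. Define $b$
linearly, sending the poles to $(\pm1,0)$, a vertex $x$ to $(0,x)$,
and the apex to $0$.

The simplices containing the apex have dimension less than $k$. On the
others, an affine map $g$ with Lipschitz constant $\lambda$ acts, in
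the coordinates $b$, by an affine map whose linear part is the sum of
a bounded operator of rank one and an operator of norm $O(\lambda)$.
Hence $Q'$ is a model of weight $k-1$.

\subhead{Proof of Theorem~1.3.}
We may assume that $k\le n$ and that the class $u$ is non-zero. Put
$t=m-n$. By Serre's theorem, $t+1\ge2p-2\ge p$.

For $1<j<p$, the spectrum $(\partial_j\wedge S^j)_{h\Sigma_j}$ is
$p$-locally trivial \cite[\S~3]{AM}, and so its homotopy groups are
finite of order prime to $p$. By \eqref{tower}, the stable class of
$u$ lifts from $\pi_{t+1}(P_1(S^1))$ to $\pi_{t+1}(P_{p-1}(S^1))$.
Assembly gives a map
$$
S^{t+1}\wedge\Delta^\bullet_+\to P_{p-1}(S^1\wedge\Delta^\bullet_+)
\to P_{p-1}(Q'(\Delta^\bullet)),
$$
where we identify reduced and unreduced suspensions up to equivalence.
Since $m+1\le pc+1$, it lifts by \eqref{conv} to a pointed family on
the $(m+1)$-skeleton. We have $m<pk\le(t+1)k$. By Lemma~5.1 with
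$A=S^{t+1}$, $A_0=*$, $a=t+1$, and $\kappa=k-1$, this family is
shrinkable on the $m$-skeleton.

Evaluate it on the simplices of a triangulated $S^{n-1}$, as in part
(2) of the proof of 7.1, sending the poles to the poles of $S^n$. We
get PL maps $\Delta^{t+1}\times S^{n-1}\to S^n$ with $k$-dilation
tending to zero. They take $\partial\Delta^{t+1}\times S^{n-1}$ and
$\Delta^{t+1}\times*$ to the meridian through the basepoint. Collapse
this meridian by a fixed PL map of degree one. The resulting maps
define a class in $\pi_m(S^n)$. By the naturality of assembly under
$P_{p-1}\to P_1$, its stabilization is that of $\pm u$. Since
$m\le2n-2$, the class is $\pm u$. It remains to use Lemma~2.2.
\qed


\head{\S~11. Almost all stems}

\begin{claim}[11.1. Lemma.]
Let $n<m\le2n-2$. A $p$-primary class in $\pi_m(S^n)$ whose mod $p$
Adams filtration is at least $s\ge1$ has depth at least $s$.
\end{claim}

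\begin{demo}[Proof.]
By Freudenthal's theorem and induction on $s$, there are compatible
$(2n-1)$-connected maps
$T^s(S^n)\to\Omega^\infty(S^n\wedge I^{\wedge s})$. So we have to lift
the stable class to $I^{\wedge s}$. This is standard.

The Adams $E_2$-term of $H\Z$ is concentrated in stem $0$. Hence, in
positive stems, the Adams spectral sequence of the sphere is that of
$I$ with the filtration raised by one (cf.\ \cite[\S~2.3]{Rav}). The
lift of our class to $I$ thus has filtration at least $s-1$. For
$a\ge1$, the spectrum $H\Z\wedge I^{\wedge a}$ is $p$-locally a wedge
of suspensions of $H\Z/p$ \cite{Koc}. So the class lifts through $s-1$
further stages of the tower $I^{\wedge a}$.
\qed
\end{demo}

\subhead{Proof of Corollary~1.4.}
Put $s=r-2+\lfloor\log_2(r-1)\rfloor$. Let $\Theta$ consist of the
positive stems in which, for some prime $p<r$, the mod $p$ Adams
$E_2$-term of the sphere is non-zero in a filtration less than $s$.
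The $E_1$-term of May's spectral sequence \cite[\S~3.2]{Rav} has
$O(\log^2N)$ multiplicative generators in stems below $N$, all of
positive filtration. So $\Theta$ has $O(\log^{2s}N)$ elements below
$N$.

Let $m-n\notin\Theta$. We may assume $k\le n$. The $p$-primary classes
in $\pi_m(S^n)$ are $k$-small by Theorem~1.3 if $p\ge r$, and by
Lemma~11.1 and Theorem~1.2 if $p<r$. They generate the group.
\qed


\end{document}
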